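\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Rg}{Rg}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
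\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title{A Saving of Order $\ell^{-1/2}$ for $\ell$-torsion in Class Groups:\\ Quadratic Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every number field $k$ and every integer $\ell>1$, we show unconditionally that a positive proportion of quadratic extensions $L/k$ satisfy $|\Cl_L[\ell]|\le \Disc(L)^{1/2-1/(3\sqrt{\ell})}$. The saving of Ellenberg and Venkatesh under GRH is $1/(2\ell)$. Over $\Q$ we obtain a saving of order $\ell^{-1/2}$ on average over smooth discriminants, and a saving of order $\ell^{-0.591}$ outside a set of arbitrarily small density. The method applies to the quadratic twists of any number field with an involution, and so to cyclic $2$-extensions, generalized quaternion extensions and multiquadratic fields.
\end{abstract}

\noindent\textbf{Key words.} $\ell$-torsion conjecture, quadratic twist, smooth discriminant, multiquadratic field

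\section{Introduction}
This paper concerns the following conjecture, which goes back to \cite{BS,Duk,Zha}.

\begin{conjecture}[$\ell$-torsion Conjecture]\label{conj}
Fix integers $\ell,n>1$. Then $|\Cl_L[\ell]|=O_{\epsilon,\ell,n}(\Disc(L)^{\epsilon})$ as $L$ runs over the number fields of degree $n$.
\end{conjecture}

The class number formula yields
\begin{equation}\label{eqn:trivial}
|\Cl_L|\cdot \Rg_L=O_{\epsilon,n}(\Disc(L)^{1/2+\epsilon}),
\end{equation}
and hence the \emph{trivial bound} $|\Cl_L[\ell]|\ll \Disc(L)^{1/2+\epsilon}$. We say that a bound has \emph{saving} $\delta$ if it replaces $1/2$ by $1/2-\delta$. The conjecture asks for the saving $1/2$, however large $\ell$ is.

We first recall the pointwise results. Ellenberg and Venkatesh \cite{EV} obtained the saving $1/(2\ell(n-1))$ under GRH. Unconditional savings were found for $\ell=2$ in \cite{BSTTTZ}, and for $\ell=3$ in small degree, see \cite{EV,CK}. Wang \cite{W1,W2} obtained a saving for every $\ell$ when $L$ is Galois and its group is nilpotent with no cyclic or quaternion Sylow subgroup. The main obstacle in those two papers is the supply of small split primes. Zero-free half-planes that provide such primes were announced in 2026 \cite{OAI,Liu}, and Frei, Sofos and Widmer \cite{FSW} apply the quasi-Riemann hypothesis to obtain pointwise savings.

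Averaging over a family gives more. Following Soundararajan \cite{Sou}, Heath-Brown and Pierce \cite{HBP} obtained the saving $3/(2\ell+2)$ on average over imaginary quadratic fields for primes $\ell\ge5$. Chan and Koymans \cite{CK} treated real quadratic fields by a related method. After \cite{EPW,FW}, Koymans and Thorner \cite{KT} obtained the average saving $1/(\ell+1)$ for quadratic extensions of any number field.

For large primes $\ell$, these savings are all $O(1/\ell)$, and the cause is not a lack of primes. The arguments show that small prime ideals $\fP$ and $\fQ$ are usually distinct modulo $\Cl_L[\ell]$, because a generator of $(\fP/\fQ)^{\ell}$ would have unusually small height. That height is no longer small once the norms of $\fP$ and $\fQ$ exceed $\Disc(L)^{C/\ell}$. Our main theorem passes this range by a factor of order $\sqrt{\ell}$ in the exponent.

\begin{theorem}\label{thm:main}
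Let $k$ be a number field and $\ell>1$ an integer. When ordered by discriminant, a positive proportion of the quadratic extensions $L/k$ satisfy
$$|\Cl_L[\ell]|\le \Disc(L)^{\frac12-\frac{1}{3\sqrt{\ell}}}.$$
\end{theorem}

The fields in question are almost all of those whose discriminant factors in a suitable way. Over $\Q$ we have the following bound for the mean, in which the smoothness exponent decays only logarithmically in $\ell$.

\begin{theorem}\label{thm:smooth}
Let $\ell>1$ and $\kappa=1/(2\log_2(4\ell))$. Let $\mathcal{S}(X)$ be the set of quadratic fields $L$ with $\Disc(L)\le X$ such that no prime factor of $\Disc(L)$ exceeds $\Disc(L)^{\kappa}$. Then
$$\sum_{L\in\mathcal{S}(X)}|\Cl_L[\ell]|=O_{\ell}\big(X^{\frac32-\frac{1}{4\sqrt{\ell}}}\big).$$
\end{theorem}

With a slightly weaker dependence on $\ell$, the proportion can be taken as close to $1$ as we like.

\begin{theorem}\label{thm:most}
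Let $\theta>1/(1+\log 2)=0.5906\ldots$ and $\epsilon>0$. There is $c=c(\theta,\epsilon)>0$ such that for every $\ell>1$, the quadratic fields with $|\Cl_L[\ell]|>\Disc(L)^{1/2-c\ell^{-\theta}}$ have upper density at most $\epsilon$.
\end{theorem}

\begin{remark}
These theorems do not use the zero-free half-planes mentioned above. They fall well short of Conjecture \ref{conj}: they are not pointwise, and they give nothing for prime discriminants. What is new is the order of magnitude of the saving as a function of $\ell$.
\end{remark}

The proof has two steps.
\begin{itemize}
\item If two prime ideals collide modulo $\ell$-torsion, we get an element $u$ of relative norm $1$ which is congruent to $1$ at the ramified primes. Suppose that the same two primes of $k$ collide in $k(\sqrt{de_1})$ and in $k(\sqrt{de_2})$, giving $u_1$ and $u_2$. If certain square classes match, then $\sqrt{u_1u_2}$ lies in the compositum. It is still congruent to $1$ above $d$, but its normalized height is half as large. This is the Halving Lemma \ref{lem:halving}.
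\item There are very few square classes, so the Cauchy--Schwarz inequality produces many matching pairs. If the discriminant has $j+1$ factors, we can repeat the construction $j$ times. Each step halves the height and squares the density of collisions. After about $\frac12\log_2\ell$ steps the height is too small for the congruence that remains. This gives the Density Lemma \ref{lem:density}.
\end{itemize}

Several ingredients are borrowed. The passage from torsion to collisions is that of \cite{EV,HBP,KT}. Extracting square roots of products of units is classical for biquadratic fields \cite{Kub}. The second step has the shape of Erd\H{o}s's box theorem \cite{Erd} and of the $q$-analogue of van der Corput's method \cite{HB,GR}. Grids of quadratic twists with matched $2$-torsion data are central to the work of Smith \cite{Smi}.

Section \ref{sec:induction} carries out the two steps and deduces a bound for twists indexed by an arbitrary product set. Section \ref{sec:factor} shows that many discriminants have the factorization we need. Section \ref{sec:main} proves the theorems above and treats some $2$-groups, including those excluded in \cite{W2}.

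\section{Notations}
\noindent
$k,F,E,L$: number fields, with rings of integers $O_k,O_F,O_E,O_L$\\
$\Disc(L)$, $\Rg_L$, $\Cl_L$: the absolute value of the discriminant, the regulator and the class group\\
$\Nm\fn$: the absolute norm of an ideal $\fn$; for $d\in O_E$ we put $\Nm_E(d)=\Nm(dO_E)$\\
$\den(t)$: the denominator ideal $\prod_{\fp}\fp^{\max\{0,-\ord_{\fp}(t)\}}$ of $t\in E$\\
$U_d$: the group of $x\in E^{\times}$ with $\ord_{\fp}(x-1)>0$ for every prime $\fp\mid d$ of $E$\\
$\omega_E(d)$: the number of primes of $E$ dividing $d$\\
$E(S,2)$: for a finite set $S$ of rational primes, the classes in $E^{\times}/E^{\times2}$ of even order at every prime not above $S$

\medskip\noindent
An element is \emph{squarefree} if it generates a squarefree ideal. Implied constants may depend on $k,F,a,\ell,j,\epsilon$ and on fixed exponents. They never depend on $X$, on the sets $\cE_i$, or on the auxiliary fields $E$. We often use that $C^{\omega_{\Q}(n)}\ll_{C,\epsilon}n^{\epsilon}$, and that a field of bounded degree has $O_\epsilon(N^{\epsilon})$ ideals of norm $N$.

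\section{Induction over Quadratic Twists}\label{sec:induction}

\subsection{Witnesses}
Every $t\in E$ can be written as
\begin{equation}\label{eqn:tu}
t=u+2+u^{-1},\qquad u\in\overline{\Q}^{\times},
\end{equation}
with $u$ unique up to inversion. We have
\begin{equation}\label{eqn:identities}
tu=(1+u)^2,\qquad (t-4)u=(u-1)^2,\qquad t(t-4)=(u-u^{-1})^2.
\end{equation}
For every non-archimedean additive valuation $w$ of $\overline{\Q}$ we also have
\begin{equation}\label{eqn:valuation}
\max\{0,-w(t)\}=|w(u)|.
\end{equation}

\begin{definition}[Witness]\label{def:witness}
Let $a,d\in O_E$ be non-zero, and let $\fn\ne O_E$ be a non-zero integral ideal. An element $t\in E$ is a \emph{witness} for $(a,d,\fn)$ if:
\begin{enumerate}
\item[(W1)] $t(t-4)\in ad\cdot E^{\times2}$;
\item[(W2)] $\den(t)=\fn$;
\item[(W3)] $\ord_{\fp}(t-4)>0$ for every prime $\fp\mid d$;
\item[(W4)] every conjugate in $\mathbb{C}$ of the number $u$ in \eqref{eqn:tu} has modulus in $[1/3,3]$.
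\end{enumerate}
\end{definition}

A witness cannot have a small denominator.

\begin{lemma}\label{lem:size}
If $d$ is squarefree in $O_E$ and $(a,d,\fn)$ has a witness, then $\Nm_E(d)\le 6^{[E:\Q]}\Nm\fn$.
\end{lemma}
\begin{proof}
By (W1), (W2) and (W3), the ideal $(t-4)\fn$ is non-zero, integral and divisible by $d$. By (W4), every conjugate of $t-4=u-2+u^{-1}$ has modulus at most $6$. Now take norms.
\end{proof}

On the other hand, large $\ell$-torsion produces many witnesses. The next lemma is a form of \cite[Proposition 2.1]{HBP} and \cite[Theorem 3.3]{KT}. We give the proof because we need (W3) and (W4).

\begin{lemma}\label{lem:collision}
Let $a,d\in O_F$ be non-zero, with $d$ a squarefree non-unit prime to $2a$, and let $L=F(\sqrt{ad})$. Suppose that $P\ge1$ primes of $F$ of norm at most $Z$ split in $L$. Let $R$ be the number of ordered pairs $(\fp,\fq)$ of distinct primes of $F$ of norm at most $Z$ for which $(a,d,(\fp\fq)^{\ell})$ has a witness in $F$. Then
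$$|\Cl_L[\ell]|\ll \Disc(L)^{1/2+\epsilon}\Big(\frac1P+\frac{R}{P^2}\Big).$$
\end{lemma}
\begin{proof}
Let $V$ be the space of real vectors indexed by the infinite places of $L$, modulo constant vectors. Give it the norm $\|x\|=\max_\nu x_\nu-\min_\nu x_\nu$. Put $\Log\beta=(\log|\beta|_\nu)_\nu\in V$, using the ordinary modulus at each place. The lattice $\Lambda=\Log O_L^{\times}$ has covolume $\asymp\Rg_L$.

A unit $\beta$ with $\|\Log\beta\|\le1$ has bounded conjugates, so it belongs to a finite set depending only on $[L:\Q]$. Hence the non-zero vectors of $\Lambda$ have length at least some $c=c([L:\Q])\in(0,1]$. Take a maximal $c/2$-separated subset of $V/\Lambda$. Comparing volumes shows that it has $O(\Rg_L)$ points. So $V/\Lambda$ can be partitioned into $O(\Rg_L)$ cells of diameter at most $1$.

Fix one ideal $\mathfrak{c}$ in each class of $\ell\Cl_L$. For each of the $P$ split primes $\fp$, choose a prime $\fP\mid\fp$ of $L$ and write $\fP^{\ell}=\beta_{\fp}\mathfrak{c}$. Label $\fp$ by $\mathfrak{c}$ and by the cell containing $\Log\beta_{\fp}$. By \eqref{eqn:trivial}, the number $M$ of possible labels satisfies
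$$M\ll \Rg_L\cdot\frac{|\Cl_L|}{|\Cl_L[\ell]|}\ll\frac{\Disc(L)^{1/2+\epsilon}}{|\Cl_L[\ell]|}.$$

Suppose $\fp\ne\fq$ have the same label. Multiplying $\beta_{\fp}/\beta_{\fq}$ by a unit, we get a generator $\beta$ of $(\fP/\fQ)^{\ell}$ with $\|\Log\beta\|\le1$. Let a bar denote conjugation over $F$, and put $u=\beta/\bar\beta$ and $t=u+2+u^{-1}\in F$. Then (W4) holds, and (W2) holds with $\fn=(\fp\fq)^{\ell}$ by \eqref{eqn:valuation}. In particular $u\ne\pm1$, so $u-u^{-1}=u-\bar u\in\sqrt{ad}\,F^{\times}$, which gives (W1). Each prime dividing $d$ ramifies in $L$. At the prime above it, $\beta$ is a unit and $\bar\beta\equiv\beta$. Thus $u\equiv1$ there, which gives (W3).

So at most $P+R$ ordered pairs have equal labels. By Cauchy--Schwarz, $P^2\le M(P+R)$, and the lemma follows.
\end{proof}

For split primes we use a result of Lemke Oliver, Thorner and Zaman \cite{LOTZ}, in the form given in \cite[Corollary 5.2]{KT} and summed over dyadic ranges.

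\begin{lemma}[\cite{LOTZ,KT}]\label{lem:split}
Let $F$ be a number field, $0<\epsilon<1/2$ and $X\ge3$. For all but $O(X^{\epsilon})$ quadratic extensions $L/F$ with $\Disc(L)\le X$, and for every $Z\ge(\log X)^{168/\epsilon}$, the number of primes of $F$ of norm at most $Z$ that split in $L$ is $\gg Z/\log Z$.
\end{lemma}

\subsection{Induction by Square Roots}
The next lemma doubles the degree of the base field and keeps the absolute norm of the denominator unchanged.

\begin{lemma}[Halving Lemma]\label{lem:halving}
Let $a,d,e_1,e_2\in O_E$ be non-zero, with $d$ prime to $2$ and $e_1e_2\notin E^{\times2}$. For $i=1,2$, let $t_i$ be a witness for $(a,de_i,\fn)$. Suppose that $t_1/4$ and $t_2/4$ have the same class in $U_d/U_d^2$. Then $E'=E(\sqrt{e_1e_2})$ contains a witness for $(ae_1,d,\fn')$, where $\fn'$ is an ideal of $O_{E'}$ with
$$\Nm\fn'=\Nm\fn.$$
\end{lemma}
\begin{proof}
By hypothesis $t_1t_2=16s^2$ for some $s\in U_d$. Write $t_i=u_i+2+u_i^{-1}$ and put
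$$v=\frac{(1+u_1)(1+u_2)}{4s},\qquad t'=v+2+v^{-1}.$$
By \eqref{eqn:identities} we have $v^2=u_1u_2$, so $t'$ satisfies (W4).

Put $r_i=u_i-u_i^{-1}$. Then $1+u_i^{\pm1}=(t_i\pm r_i)/2$ and $(1+u_i)(1+u_i^{-1})=t_i$. It follows that $v^{-1}=(1+u_1^{-1})(1+u_2^{-1})/(4s)$, and therefore
\begin{equation}\label{eqn:v}
v+v^{-1}=\frac{t_1t_2+r_1r_2}{8s},\qquad v-v^{-1}=r_1\cdot\frac{t_2+t_1r_2/r_1}{8s}.
\end{equation}
Since $r_i^2\in ade_iE^{\times2}$, both $r_1r_2$ and $r_2/r_1$ lie in $\sqrt{e_1e_2}\,E^{\times}$. Hence $t'\in E'$.

Let $\sigma$ generate $\Gal(E'/E)$. It changes the sign of $r_1r_2$, which in the formula for $t'$ amounts to replacing $u_2$ by $u_2^{-1}$. So $\sigma t'=v_*+2+v_*^{-1}$ with $v_*^2=u_1/u_2$. Put $\fn'=\den(t')$, and let $w$ be a non-archimedean valuation of $\overline{\Q}$. By \eqref{eqn:valuation} we have $|w(u_1)|=|w(u_2)|=w(\fn)$, and so
$$w(\fn')+w(\sigma\fn')=\frac{|w(u_1)+w(u_2)|}{2}+\frac{|w(u_1)-w(u_2)|}{2}=w(\fn).$$
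Thus $\fn'\cdot\sigma\fn'=\fn O_{E'}$. Taking absolute norms gives $\Nm\fn'=\Nm\fn$, and (W2) holds.

In particular $\fn'\ne O_{E'}$, so $t'\ne0,4$. The second formula in \eqref{eqn:v} now gives
$$t'(t'-4)=(v-v^{-1})^2\in r_1^2E'^{\times2}=ae_1d\cdot E'^{\times2},$$
which is (W1). Finally let $w(d)>0$. Then $w(t_i-4)>0$, so $u_i\equiv1$ at $w$ by \eqref{eqn:identities} and \eqref{eqn:valuation}. Also $s\equiv1$, and $2$ is a unit at $w$. Hence $v\equiv1$ and $t'\equiv4$, which is (W3).
\end{proof}

The hypothesis on square classes costs very little, by the following form of genus theory.

\begin{lemma}\label{lem:classes}
Let $S$ be a finite set of rational primes. Let $E/F$ be a tower of $i$ quadratic extensions, unramified at all finite primes not above $S$.
\begin{enumerate}
\item We have $|E(S,2)|\le\big(|\Cl_F|\cdot2^{[F:\Q](|S|+1)}\big)^{2^i}$.
\item Let $d\in O_E$ be prime to $2$. The elements of $U_d$ whose square class lies in $E(S,2)$ meet at most $2^{\omega_E(d)}|E(S,2)|$ cosets of $U_d^2$.
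\end{enumerate}
\end{lemma}
\begin{proof}
The group $F(S,2)$ is an extension of the $2$-torsion of the $S$-class group by the $S$-units modulo squares. This gives (1) for $i=0$. Now let $E'/E$ be quadratic and unramified outside $S$. The norm maps $E'(S,2)$ to $E(S,2)$. If the norm of $x\in E'^{\times}$ is $y^2$ with $y\in E$, then Hilbert's Theorem 90 gives $x/y=z/\bar z$ for some $z\in E'^{\times}$. So $x=bz^2$ with $b\in E^{\times}$. If moreover $x$ lies in $E'(S,2)$, then $b$ lies in $E(S,2)$, because $E'/E$ is unramified outside $S$. Hence $|E'(S,2)|\le|E(S,2)|^2$, and (1) follows by induction.

If $y^2\in U_d$, then $y\equiv\pm1$ at each prime dividing $d$, and $y\in U_d$ when all the signs are $+$. So the kernel of $U_d/U_d^2\to E^{\times}/E^{\times2}$ has order at most $2^{\omega_E(d)}$. This proves (2).
\end{proof}

\subsection{Induction by Cauchy--Schwarz}
Fix a number field $F$, a non-zero $a\in O_F$ and an integer $j\ge1$.

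\begin{definition}[Box]
A \emph{box of level $X$} is a product $\cE=\cE_0\times\cdots\times\cE_j$ of finite non-empty subsets of $O_F\setminus\{0\}$ such that distinct elements of each $\cE_i$ generate distinct ideals, and $\Nm_F(e_0\cdots e_j)\le X$ for every tuple in $\cE$. A tuple is \emph{admissible} if its product $d=e_0\cdots e_j$ is squarefree and prime to $2a$. We put
$$Y(\cE)=\min_{e\in\cE_0}\Nm_F(e),\qquad \Delta(\cE)=\sum_{i=1}^{j}|\cE_i|^{-2^{1-i}}.$$
\end{definition}

\begin{lemma}[Density Lemma]\label{lem:density}
Let $\cE$ be a box of level $X$, and let $\fn$ be an ideal of $O_F$ with
\begin{equation}\label{eqn:range}
1<\Nm\fn<\big(6^{-[F:\Q]}\,Y(\cE)\big)^{2^j}.
\end{equation}
Then the number of admissible tuples for which $(a,d,\fn)$ has a witness is $O(X^{\epsilon}|\cE|\Delta(\cE))$, uniformly in $\fn$.
\end{lemma}
\begin{proof}
Write $N=\Nm\fn$, so that $N\le X^{2^j}$. For $0\le i\le j$, a \emph{datum of stage $i$} consists of:
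\begin{itemize}
\item elements $e_h,e_h'\in\cE_h$ for $1\le h\le i$, such that $E=F(\sqrt{e_1e_1'},\ldots,\sqrt{e_ie_i'})$ has degree $2^i$ over $F$;
\item an ideal $\mathfrak{m}$ of $O_E$ of absolute norm $N$.
\end{itemize}
Given a datum, put $a'=ae_1\cdots e_i$ and $q=2a\prod_{h=1}^{i}e_he_h'$. The extension $E/F$ is unramified at the finite primes not dividing $q$. Let
$$\cT\subset\cE_0\times\cE_{i+1}\times\cdots\times\cE_j$$
be the set of tuples whose product $d$ is squarefree in $O_F$, is prime to $q$, and is such that $(a',d,\mathfrak{m})$ has a witness in $E$. Let $\rho_i$ be the largest density of $\cT$ in this product over all data of stage $i$, with $\rho_i=0$ if there are none. We need to show that $\rho_0\ll X^{\epsilon}\Delta(\cE)$.

\textbf{Step 1 (The last stage).} Let $i=j$ and suppose $e_0\in\cT$. Since $e_0$ is prime to $q$, it remains squarefree in $O_E$. Lemma \ref{lem:size} gives
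$$Y(\cE)^{2^j}\le\Nm_E(e_0)\le6^{2^j[F:\Q]}N,$$
contrary to \eqref{eqn:range}. Hence $\rho_j=0$.

\textbf{Step 2 (Square classes).} Fix a datum of stage $i<j$. Write the elements of $\cT$ as $(x,e)$, with $e\in\cE_{i+1}$ and
$$x\in\cX=\cE_0\times\cE_{i+2}\times\cdots\times\cE_j.$$
Let $d(x)$ be the product of the entries of $x$. For each $(x,e)\in\cT$ choose a witness $t=t(x,e)$ for $(a',d(x)e,\mathfrak{m})$. By (W3) we have $t/4\in U_{d(x)}$.

Let $S$ be the set of rational primes dividing $N\cdot\Nm_F(q)$. We claim that $t$ lies in $E(S,2)$. Let $\fp$ be a prime of $E$ not above $S$, so that $t$ is integral at $\fp$. If $\fp\mid d(x)e$, then $t\equiv4$ is a unit at $\fp$. Otherwise $t(t-4)$ has even order at $\fp$ by (W1), and at most one of its two factors is a non-unit. In both cases $\ord_{\fp}(t)$ is even, which proves the claim.

The integers $N$, $\Nm_F(q)$ and $\Nm_F(d(x))$ are all $O(X^{O(1)})$. By Lemma \ref{lem:classes}, for each $x$ the elements $t(x,e)/4$ therefore lie in $O(X^{\epsilon})$ classes of $U_{d(x)}/U_{d(x)}^2$. Let $H$ be the number of triples $(x,e,e')$ such that $(x,e)$ and $(x,e')$ lie in $\cT$ and have the same class. By Cauchy--Schwarz,
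\begin{equation}\label{eqn:lower}
|\cT|^2\ll X^{\epsilon}|\cX|\cdot H.
\end{equation}

\textbf{Step 3 (Passing to the next stage).} The triples with $e=e'$ contribute $|\cT|$ to $H$. Consider a triple with $e\ne e'$. The ideals $eO_F$ and $e'O_F$ are distinct, squarefree and prime to $q$. So some prime of $F$ that is unramified in $E$ divides $ee'$ exactly once, and $ee'\notin E^{\times2}$.

By Lemma \ref{lem:halving}, the field $E(\sqrt{ee'})$ contains a witness for $(a'e,d(x),\mathfrak{m}')$, for some ideal $\mathfrak{m}'$ of norm $N$. Moreover $d(x)$ is squarefree and prime to $qee'$. Thus $x$ lies in the set attached to the datum of stage $i+1$ with $e_{i+1}=e$, $e_{i+1}'=e'$ and ideal $\mathfrak{m}'$. Given $e$ and $e'$, there are $O(X^{\epsilon})$ choices for $\mathfrak{m}'$. Hence
\begin{equation}\label{eqn:upper}
H\ll|\cT|+X^{\epsilon}|\cE_{i+1}|^2\,|\cX|\,\rho_{i+1}.
\end{equation}

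Let $\rho=|\cT|/(|\cX||\cE_{i+1}|)$. Combining \eqref{eqn:lower} and \eqref{eqn:upper} gives $\rho^2\ll X^{2\epsilon}(\rho|\cE_{i+1}|^{-1}+\rho_{i+1})$. Therefore
$$\rho_i\ll X^{2\epsilon}\big(|\cE_{i+1}|^{-1}+\rho_{i+1}^{1/2}\big).$$
Iterating from $\rho_j=0$ gives $\rho_0\ll X^{4\epsilon}\Delta(\cE)$. Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

We can now bound the $\ell$-torsion on average over any box.

\begin{theorem}\label{thm:box}
Let $\ell>1$, and let $\cE$ be a box of level $X$ with $Y(\cE)>1$. Then
$$\sum_{\textnormal{admissible}}\big|\Cl_{F(\sqrt{ae_0\cdots e_j})}[\ell]\big|\ll X^{1/2+\epsilon}\,|\cE|\,\Big(Y(\cE)^{-2^{j-1}/\ell}+\Delta(\cE)\Big).$$
\end{theorem}
\begin{proof}
All the fields in the sum have discriminant $O(X)$. Put
$$Z=\tfrac12\big(6^{-[F:\Q]}\,Y(\cE)\big)^{2^{j-1}/\ell}.$$
We may assume that $X$ is large and $Z\ge X^{\epsilon}$, since otherwise the trivial bound suffices.

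A field in the sum determines the ideal $e_0\cdots e_jO_F$ through its ramification, so it arises from $O(X^{\epsilon})$ tuples. The exceptional fields in Lemma \ref{lem:split} therefore contribute $O(X^{1/2+3\epsilon})$. This is acceptable, because $|\cE|\Delta(\cE)\ge1$.

For the other fields we apply Lemma \ref{lem:collision} with $P\gg Z/\log Z$. There are $O(Z^2)$ pairs $(\fp,\fq)$, and each ideal $\fn=(\fp\fq)^{\ell}$ has norm at most $Z^{2\ell}$, so it satisfies \eqref{eqn:range}. By Lemma \ref{lem:density}, the sum of $R$ over the admissible tuples is $O(Z^2X^{\epsilon}|\cE|\Delta(\cE))$. These fields thus contribute $O(X^{1/2+3\epsilon}|\cE|(Z^{-1}+\Delta(\cE)))$.
\end{proof}

\section{Factorable Discriminants}\label{sec:factor}
Fix an extension $F/k$ of degree $m$, a non-zero $a\in O_F$ and an integer $\ell>1$. For $j\ge1$ put
\begin{equation}\label{eqn:delta}
\delta_j(\ell,m)=\frac{1}{m(2^j-1)+2^{1-j}\ell},\qquad \delta(\ell,m)=\max_{j\ge1}\delta_j(\ell,m).
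\end{equation}
If $\ell>m$, there is a unique $j\ge1$ with $\sqrt{\ell/m}\le2^j<2\sqrt{\ell/m}$. Since $x+2/x\le3$ for $1\le x\le2$, this $j$ satisfies
\begin{equation}\label{eqn:best-j}
\delta_j(\ell,m)>\frac{1}{3\sqrt{\ell m}},\qquad j<\tfrac12\log_2(4\ell/m).
\end{equation}

Choose a generator for each non-zero principal ideal of $O_k$ and call it \emph{standard}. When $k=\Q$ we take the positive generator.

\begin{definition}[Factorable Element]\label{def:factorable}
Let $\eta>0$. An element $d\in O_k$ is \emph{$(j,\eta)$-factorable at $X$} if it is squarefree, is prime to $2a\Disc(F)$, has $\Nm_k(d)\le X$, and is a product $e_0e_1\cdots e_j$ of standard generators with
$$\Nm_k(e_0)\ge X^{2^{1-j}\ell\eta/m},\qquad \Nm_k(e_i)\ge X^{2^{i-1}\eta}\quad(1\le i\le j).$$
\end{definition}

The exponents in this definition add up to $\eta/(m\delta_j(\ell,m))$. We give three sources of factorable elements.

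\subsection{General Base Fields}
\begin{lemma}\label{lem:many}
Let $0<\eta<m\delta_j(\ell,m)$. For large $X$, there are $\gg X$ ideals of $O_k$ of norm in $(X/2,X]$ which have a generator that is $(j,\eta)$-factorable at $X$.
\end{lemma}
\begin{proof}
Choose $0<\kappa<\eta$ with $\eta/(m\delta_j(\ell,m))+j\kappa<1$. For $1\le i\le j$ take a principal prime $\fp_i$ with
$$X^{2^{i-1}\eta}<\Nm\fp_i\le X^{2^{i-1}\eta+\kappa}.$$
These ranges are disjoint. By the prime ideal theorem for the principal class, $\sum1/\Nm\fp_i\gg1$ over each range. Put $T=X/\Nm(\fp_1\cdots\fp_j)$. For large $X$ we have $T/2\ge X^{2^{1-j}\ell\eta/m}$.

There are $\gg T$ squarefree principal ideals $\mathfrak{e}$ prime to $2a\Disc(F)$ with norm in $(T/2,T]$. Only $O(TX^{-\eta})$ of them are divisible by some $\fp_i$, and we discard those. This leaves $\gg X$ tuples $(\mathfrak{e},\fp_1,\ldots,\fp_j)$, and for each of them the product of the standard generators is factorable. An ideal of norm at most $X$ has at most $1/\eta$ prime factors of norm exceeding $X^{\eta}$. So each product ideal arises from $O(1)$ tuples.
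\end{proof}

\subsection{Smooth Integers}
In the rest of this section $k=F=\Q$ and $a\in\{\pm1,\pm2\}$.

\begin{lemma}\label{lem:smooth}
Let $\kappa>0$ and $0<\eta<(1-j\kappa)\delta_j(\ell,1)$. For large $X$, every odd squarefree $d\in(X/16,X]$ with no prime factor exceeding $X^{\kappa}$ is $(j,\eta)$-factorable at $X$.
\end{lemma}
\begin{proof}
For $i=1,\ldots,j$ in turn, multiply unused prime factors of $d$ until their product $e_i$ first reaches $X^{2^{i-1}\eta}$. Then $e_i\le X^{2^{i-1}\eta+\kappa}$. By hypothesis,
$$(2^j-1)\eta+j\kappa+2^{1-j}\ell\eta<1.$$
So for large $X$ the primes do not run out, and the remaining factor $e_0$ is at least $X^{2^{1-j}\ell\eta}$.
\end{proof}

\subsection{Typical Integers}
\begin{lemma}\label{lem:typical}
Let $1/(1+\log2)<\theta<1$ and $\epsilon>0$. There is $c_0=c_0(\theta,\epsilon)>0$ with the following property. For every $\ell>1$ there are $j\ge1$ and $\eta\ge c_0\ell^{-\theta}$ such that all but $(\epsilon+o(1))X$ of the odd squarefree positive integers $d\le X$ are $(j,\eta)$-factorable at $X$.
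\end{lemma}
\begin{proof}
Put $b=2^{\theta/(1-\theta)}$, so that $\log b>1$ and $b=(2b)^{\theta}$. Fix $\mu$ with $1<\mu<\log b$, and let $0<\gamma<1/3$. For $y\ge1$, let $\omega_y(d)$ count the primes dividing $d$ in $(X^{\gamma b^{-y}},X^{1/3}]$. Put
$$A=\log\frac{1}{3\gamma},\qquad \lambda_y=A+y\log b.$$
For fixed $y$, Mertens' theorem shows that $\omega_y$ has mean $\lambda_y+o(1)$ and second moment at most $\lambda_y^2+\lambda_y+o(1)$ on the integers up to $X$. By Chebyshev's inequality, the integers with $\omega_y(d)<\mu y$ have upper density at most
$$\frac{\lambda_y}{(\lambda_y-\mu y)^2}\ll_{b,\mu}\frac{1}{A+y}.$$
The sum of the right side over $y=1,\mu,\mu^2,\ldots$ tends to $0$ with $\gamma$. Fix $\gamma=\gamma(\theta,\epsilon)$ so that the sum of these densities is at most $\epsilon$.

Let $j\ge1$ be least with $(2b)^j\ge2\ell$, and put $\eta=\gamma b^{-j-1}$. Then $b^{j-1}<(2\ell)^{\theta}$, so $\eta\ge\gamma b^{-2}(2\ell)^{-\theta}$. Discard the at most $(\epsilon+o(1))X$ integers with $\omega_y(d)<\mu y$ for some $y=\mu^s\le j+1$, where $s\ge0$ is an integer.

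Let $d$ be one of the remaining odd squarefree integers, and let $p_1>p_2>\cdots$ be its prime factors. For $1\le i\le j+1$, choose $s$ with $\mu^s\le i<\mu^{s+1}$. Then $\omega_i(d)\ge\omega_{\mu^s}(d)>i$, so $p_i$ exists and $p_i>X^{\gamma b^{-i}}$. Take $e_i=p_{j+2-i}$ for $1\le i\le j$, and let $e_0$ be the remaining factor. Then
$$e_i>X^{b^{i-1}\eta}\ge X^{2^{i-1}\eta},\qquad e_0\ge p_1>X^{b^j\eta}\ge X^{2^{1-j}\ell\eta},$$
so $d$ is factorable.
\end{proof}

\section{$\ell$-torsion in Class Groups of Quadratic Twists}\label{sec:main}

\subsection{Proof of the Main Theorems}
We keep $F/k$, $m$, $a$ and $\ell$ as at the start of Section \ref{sec:factor}, and write $L_d=F(\sqrt{ad})$.

\begin{theorem}\label{thm:factorable}
For $j\ge1$ and $\eta>0$,
$$\sum_{d}|\Cl_{L_d}[\ell]|\ll X^{m/2+1-\eta+\epsilon},$$
where $d$ runs over the elements of $O_k$ that are $(j,\eta)$-factorable at $X$.
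\end{theorem}
\begin{proof}
We may assume $X$ is large. Fix a factorization of each $d$, and sort these by the powers of two $T_i$ with $T_i\le\Nm_k(e_i)<2T_i$. There are $O((\log X)^{j+1})$ cases, and $T_0\cdots T_j\le X$ in each.

In a given case, let $\cE_i$ be the set of all standard generators with norm in $[T_i,2T_i)$, so that $|\cE_i|\ll T_i$. Viewed in $O_F$, these sets form a box of level $O(X^m)$ with $Y(\cE)\gg X^{2^{1-j}\ell\eta}$. The tuples we need are admissible, because $d$ is prime to $\Disc(F)$. We have
$$|\cE|\,Y(\cE)^{-2^{j-1}/\ell}\ll X^{1-\eta},\qquad |\cE|\,|\cE_i|^{-2^{1-i}}\ll XT_i^{-2^{1-i}}\ll X^{1-\eta}\quad(1\le i\le j).$$
The result now follows from Theorem \ref{thm:box}.
\end{proof}

\begin{theorem}\label{thm:twists}
Let $0<\delta<\delta(\ell,m)$. For large $X$, there are $\gg X$ distinct fields $L_d$, with $d\in O_k$ squarefree and prime to $2a\Disc(F)$, such that $\Disc(L_d)\asymp X^m$ and
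$$|\Cl_{L_d}[\ell]|\le\Disc(L_d)^{1/2-\delta}.$$
If $\ell>m$, we may take $\delta=1/(3\sqrt{\ell m})$.
\end{theorem}
\begin{proof}
Choose $j$ and $\eta$ with $m\delta<\eta<m\delta_j(\ell,m)$. Take one factorable generator $d$ for each ideal in Lemma \ref{lem:many}. The fields $L_d$ ramify at different sets of primes, so they are distinct, and $\Disc(L_d)\asymp\Nm_k(d)^m\asymp X^m$. By Theorem \ref{thm:factorable}, the stated bound fails for $O(X^{1-\eta+m\delta+\epsilon})=o(X)$ of them. The last sentence follows from \eqref{eqn:best-j}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:twists} with $F=k$ and $a=1$. The field $k$ has $O(X)$ quadratic extensions of discriminant at most $X$ \cite{DW}, so the fields obtained form a positive proportion.
\end{proof}

Every quadratic field is $\Q(\sqrt{ad})$ with $a\in\{\pm1,\pm2\}$ and $d$ odd, positive and squarefree. Its discriminant lies between $d$ and $8d$ in absolute value.

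\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Take $j$ as in \eqref{eqn:best-j} with $m=1$. Then $j\kappa<1/4$, so we can choose $\eta$ with
$$\frac{1}{4\sqrt{\ell}}<\eta<(1-j\kappa)\delta_j(\ell,1).$$
By Lemma \ref{lem:smooth} and Theorem \ref{thm:factorable}, the fields in $\mathcal{S}(X)$ with discriminant exceeding $X/2$ contribute $O(X^{3/2-\eta+\epsilon})$. Take $\epsilon$ small and sum over dyadic ranges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:most}]
We may assume $\theta<1$. There are $(6/\pi^2+o(1))X$ quadratic fields with $\Disc(L)\le X$. Apply Lemma \ref{lem:typical} with $\epsilon/8$ in place of $\epsilon$. Since there are four values of $a$, the fields for which $d$ is not factorable have upper density at most $\epsilon$.

By Theorem \ref{thm:factorable}, all but $o(X)$ of the other fields satisfy $|\Cl_L[\ell]|\le X^{1/2-3\eta/4}$. All but $o(X)$ also satisfy $\Disc(L)\ge X/\log X$. For large $X$ these two inequalities give $|\Cl_L[\ell]|\le\Disc(L)^{1/2-\eta/2}$. So we may take $c=c_0/2$.
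\end{proof}

\subsection{Discussion on $2$-Groups}
The pointwise theorem of \cite{W2} excludes cyclic and generalized quaternion $2$-groups, because they have only one involution. That same property makes a single family of twists a positive proportion of all the fields.

\begin{corollary}
Let $G$ be a Galois group over $\Q$ with a central involution, and let $\ell>m=|G|/2$. For large $T$, there are $\gg T^{2/|G|}$ Galois fields $L$ with group $G$ and $\Disc(L)\le T$ such that
$$|\Cl_L[\ell]|\le\Disc(L)^{\frac12-\frac{1}{3\sqrt{\ell m}}}.$$
If $G$ is a cyclic $2$-group or a generalized quaternion group, these form a positive proportion of all Galois fields with group $G$.
\end{corollary}
\begin{proof}
Let $G=\Gal(L_1/\Q)$, let $F$ be the fixed field of a central involution $z$, and write $L_1=F(\sqrt a)$ with $a\in O_F$. Let $d>1$ be squarefree and prime to $2a\Disc(F)$. Then $L_1(\sqrt d)$ has group $G\times\{\pm1\}$, and $L_d$ is the fixed field of the central element $(z,-1)$. Hence $\Gal(L_d/\Q)\simeq G$, and Theorem \ref{thm:twists} with $k=\Q$ gives the first claim. For a $2$-group with a unique involution, the total number of fields is $O(T^{2/|G|})$ \cite{KP}.
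\end{proof}

For elementary abelian $2$-groups, which are among the groups studied in \cite{W1}, most quadratic subfields have factorable discriminants automatically. Ordering the fields by the size of their generators, we get a bound for almost all of them.

\begin{corollary}
Let $\ell>1$ and $r\ge4\log_2(4\ell)$. There is $c>0$ such that, for all but $O_{\ell,r}(X^{r-c})$ tuples of pairwise coprime odd squarefree integers $d_1,\ldots,d_r\in(X,2X]$, the field $L=\Q(\sqrt{d_1},\ldots,\sqrt{d_r})$ satisfies
$$|\Cl_L[\ell]|\le\Disc(L)^{\frac12-\frac{1}{4\sqrt{\ell}}}.$$
\end{corollary}
\begin{proof}
Take $j$ as in \eqref{eqn:best-j} with $m=1$, and write $\delta=\delta_j(\ell,1)$. For non-empty $I\subset\{1,\ldots,r\}$, let $d_I=\prod_{i\in I}d_i$ and $K_I=\Q(\sqrt{d_I})$.

Suppose $|I|>j$. For $1\le i\le j$, let $e_i$ be a product of $\lceil2^{i-1}\delta(|I|-j)\rceil$ of the factors of $d_I$, using each factor at most once. By \eqref{eqn:delta}, at least $2^{1-j}\ell\delta(|I|-j)$ factors remain for $e_0$. So for every $0<\eta<\delta(1-j/|I|)$ and large $X$, the integer $d_I$ is $(j,\eta)$-factorable at $(2X)^{|I|}$. Each value of $d_I$ comes from $O(X^{r-|I|+\epsilon})$ tuples. By Theorem \ref{thm:factorable}, all but $O(X^{r-\epsilon})$ tuples satisfy
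$$|\Cl_{K_I}[\ell]|\ll X^{|I|/2-\delta(|I|-j)+3\epsilon}.$$
For $|I|\le j$ this holds by the trivial bound.

The odd part of $\Cl_L$ is the direct sum of the odd parts of the groups $\Cl_{K_I}$. The group $\Cl_L[2]$ is a quotient of $L(\emptyset,2)$, so it has order $O(X^{\epsilon})$ by Lemma \ref{lem:classes}. The same then holds for the $2$-part of $\Cl_L[\ell]$. Since $\Disc(L)=\prod_I\Disc(K_I)\asymp X^{r2^{r-1}}$, multiplying over $I$ gives
$$|\Cl_L[\ell]|\ll\Disc(L)^{1/2-(1-2j/r)\delta+O(\epsilon)}.$$
Finally $2j/r<1/4$ and $\delta>1/(3\sqrt{\ell})$, so it suffices to take $\epsilon$ small.
\end{proof}

\subsection{On $\delta(\ell,m)$}
We compare the savings \eqref{eqn:delta} with earlier ones when $m=1$. Putting $j=0$ in the formula gives $1/(2\ell)$, the saving of \cite{EV}. The case $j=1$ gives $1/(\ell+1)$, the saving of \cite{KT}. The case $j=2$ gives $2/(\ell+6)$. This exceeds the saving of \cite{KT} for $\ell\ge5$, and the saving $3/(2\ell+2)$ of \cite{HBP} for $\ell\ge15$. For $\ell=101$ we have $\delta(\ell,1)>1/28$, against $1/68$ in \cite{HBP}. We stress that \cite{HBP,KT} average over all discriminants, while we need factorable ones.

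Theorem \ref{thm:box} does not require the factor $e_0$ to vary. So it also applies to short families of twists of an arbitrary field.

\begin{example}[$F=\Q$, short families]
Let $D>1$ be any odd squarefree integer. Take $\cE_0=\{D\}$, and for $1\le i\le j$ let $\cE_i$ be the set of integers in $[T_i,2T_i)$, where $T_i=D^{2^{i+j-2}/\ell}$. The twisting parameter $e=e_1\cdots e_j$ is then $O(D^{4^j/(2\ell)})$. Theorem \ref{thm:box} improves the trivial bound for the sum of $|\Cl_{\Q(\sqrt{\pm De})}[\ell]|$ by a factor $D^{2^{j-1}/\ell-\epsilon}$. For fixed $j$ and large $\ell$, the saving is about $2^j$ times that of \cite{EV}, in a family of only $D^{O(1/\ell)}$ twists.
\end{example}

\begin{thebibliography}{99}
\bibitem{BSTTTZ} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman and Y. Zhao, Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves, \emph{J. Amer. Math. Soc.} 33 (2020).
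\bibitem{BS} A. Brumer and J. H. Silverman, The number of elliptic curves over $\Q$ with conductor $N$, \emph{Manuscripta Math.} 91 (1996).
\bibitem{CK} S. Chan and P. Koymans, A new pointwise bound for $3$-torsion of class groups, preprint (2025).
\bibitem{DW} B. Datskovsky and D. J. Wright, Density of discriminants of cubic extensions, \emph{J. Reine Angew. Math.} 386 (1988).
\bibitem{Duk} W. Duke, Bounds for arithmetic multiplicities, \emph{Proceedings of the ICM}, Berlin (1998).
\bibitem{EPW} J. Ellenberg, L. B. Pierce and M. M. Wood, On $\ell$-torsion in class groups of number fields, arXiv:1606.06103.
\bibitem{EV} J. Ellenberg and A. Venkatesh, Reflection principles and bounds for class group torsion, \emph{Int. Math. Res. Not.} (2007).
\bibitem{Erd} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, \emph{Israel J. Math.} 2 (1964).
\bibitem{FSW} C. Frei, E. Sofos and M. Widmer, Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields, arXiv:2610.18491.
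\bibitem{FW} C. Frei and M. Widmer, Averages and higher moments for the $\ell$-torsion in class groups, arXiv:1810.04732.
\bibitem{GR} S. W. Graham and C. J. Ringrose, Lower bounds for least quadratic nonresidues, in \emph{Analytic Number Theory}, Progr. Math. 85 (1990).
\bibitem{HB} D. R. Heath-Brown, Hybrid bounds for Dirichlet $L$-functions, \emph{Invent. Math.} 47 (1978).
\bibitem{HBP} D. R. Heath-Brown and L. B. Pierce, Averages and moments associated to class numbers of imaginary quadratic fields, \emph{Compos. Math.} 153 (2017).
\bibitem{KP} P. Koymans and C. Pagano, On Malle's conjecture for nilpotent groups, \emph{Trans. Amer. Math. Soc. Ser. B} 10 (2023).
\bibitem{KT} P. Koymans and J. Thorner, Bounds for moments of $\ell$-torsion in class groups, arXiv:2309.07204.
\bibitem{Kub} T. Kubota, \"Uber den bizyklischen biquadratischen Zahlk\"orper, \emph{Nagoya Math. J.} 10 (1956).
\bibitem{LOTZ} R. J. Lemke Oliver, J. Thorner and A. Zaman, An approximate form of Artin's holomorphy conjecture and non-vanishing of $L$-functions, \emph{Invent. Math.} 235 (2024).
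\bibitem{Liu} B. Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.
\bibitem{OAI} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\mathrm{Re}\,s>7/8$, preprint (2026).
\bibitem{Smi} A. Smith, $2^{\infty}$-Selmer groups, $2^{\infty}$-class groups, and Goldfeld's conjecture, arXiv:1702.02325.
\bibitem{Sou} K. Soundararajan, Divisibility of class numbers of imaginary quadratic fields, \emph{J. London Math. Soc.} 61 (2000).
\bibitem{W1} J. Wang, Pointwise bound for $\ell$-torsion in class groups: elementary abelian extensions, arXiv:2001.03077.
\bibitem{W2} J. Wang, Pointwise bound for $\ell$-torsion in class groups II: nilpotent extensions, arXiv:2006.10295.
\bibitem{Zha} S.-W. Zhang, Equidistribution of CM-points on quaternion Shimura varieties, \emph{Int. Math. Res. Not.} (2005).
\end{thebibliography}
\end{document}
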